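\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bg}{\mathbf{g}}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title[Everywhere regularity]{Everywhere regularity for a polyconvex system in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that minimizers of $\int |D\bu|^2 + (\det D\bu)^2$, for maps from the plane to the plane, are smooth. The same holds when the square of the Jacobian is replaced by any smooth convex function with subcubic, doubling growth. No smallness, sign condition on the Jacobian, or gradient bound is assumed.
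\end{abstract}
\maketitle

\section{Introduction}
This paper is about interior regularity for minimizers of
\begin{equation}\label{Energy}
E(\bu) = \int F(D\bu) + \frac{\kappa}{2}|\bu - \bu_0|^2\,dx, \qquad F(X) = \frac12|X|^2 + h(\det X).
\end{equation}
The map $\bu$ takes a domain $\Omega \subset \R^2$ to $\R^2$, the map $\bu_0$ is smooth, and $\kappa \geq 0$ is a constant. The function $h : \R \to [0,\infty)$ is smooth and convex, and satisfies
\begin{equation}\label{Doubling}
h(2d) \leq K h(d) + C_0 \quad \text{for all } d \in \R, \text{ with } K < 8.
\end{equation}
We call $\bu \in W^{1,2}_{loc}$ a local minimizer if, in every ball $B \Subset \Omega$, its energy is finite and is no larger than that of any map in $\bu + W^{1,2}_0(B)$. The main case is $\kappa = 0$ and $h(d) = d^2$ or $(d-1)^2$. This is the model polyconvex functional: a neo-Hookean energy with a finite penalty for change of area. The case $\kappa > 0$ is one step of the implicit scheme for its gradient flow.

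For uniformly convex integrands, planar minimizers are smooth. Morrey's proof \cite{Mo} differentiates the Euler--Lagrange system and uses only a linear theorem. The corresponding gradient flows are smooth by a result of Ne\v{c}as and \v{S}ver\'ak \cite{NS}. Mooney \cite{M} showed that no linear continuity theorem lies behind this second result, since linear parabolic systems in the plane can blow up. In \cite{M} self-similar blowup is tied to the failure of a Liouville theorem, and a sign condition on one scalar quantity is shown to restore that theorem.

The linear approach also breaks down in the stationary problem, once convexity is weakened to the polyconvexity required in elasticity. The differentiated system then satisfies only the Legendre--Hadamard condition. For smooth strongly quasiconvex or polyconvex integrands, weak solutions can be nowhere $C^1$ (\cite{MS}, \cite{Sz}). Under standard growth conditions minimizers are smooth off a closed null set (\cite{E}, \cite{AF2}) of dimension less than two (\cite{KM}, \cite{DKMS}). Guerra and Tione \cite{GT2} recently showed that this set can be nonempty for maps from $\R^2$ to $\R^6$. Everywhere regularity must therefore come from the structure of the particular integrand. The area integrand is one such case \cite{HMT}; see \cite{GT1} for conformally invariant energies and for an overview.

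For the model functional, Fusco and Hutchinson \cite{FH} proved that minimizers are continuous and partially regular. Bauman, Owen and Phillips \cite{BOP} found maximum principles for smooth solutions, and deduced estimates from high integrability of the gradient and its inverse. For Lipschitz $h$ there are results on higher integrability \cite{DP}, and on smoothness when $h'$ is small enough to make the problem convex \cite{De}. To our knowledge it remained open whether minimizers of the model functional have singular points (see \cite{B} for the regularity problem in elasticity). We show that they do not.

\begin{thm}\label{Main}
Every local minimizer of \eqref{Energy} belongs to $C^\infty(\Omega; \R^2)$.
\end{thm}

The proof gives a gradient bound in terms of the energy alone. As a consequence we obtain:

\begin{thm}\label{Entire}
Let $\bu$ be a local minimizer on $\R^2$ with $\kappa = 0$. If
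$$\liminf_{R \to \infty} R^{-2}\int_{B_R} F(D\bu)\,dx < \infty,$$
then $\bu$ is affine.
\end{thm}

\begin{rem}
The integrand is convex when $|h'| \leq 1$. For $h(d) = d^2$ it is not convex, even after adding a null Lagrangian, and its growth is quadratic in some directions and quartic in others.
\end{rem}

\begin{rem}
Theorem \ref{Main} shows that every step of the implicit scheme, started from smooth data, is smooth in the interior. The estimates are not uniform in the time step, and we do not settle whether the flow itself can blow up. We also do not treat energies with $h(d) \to \infty$ as $d \to 0^+$.
\end{rem}

The proof is built on the function
$$z(X) = \frac12|X|^2 + f(\det X), \qquad f(d) = d\,h'(d) - h(d).$$
The fact that $z(D\bu)$ obeys the maximum principle for smooth solutions is due to \cite{BOP}. Two difficulties separate this from regularity. First, a minimizer is not known to be smooth, and the usual regularizations destroy the maximum principle. Second, one needs an estimate that starts from $z \in L^1$.

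We deal with the first difficulty when $h$ is affine outside a compact interval. Combining the outer and inner variation equations gives a two-point inequality that substitutes for convexity at large gradients, and this leads to a Lipschitz bound. We then blow up at points where $z$ is almost maximal. If there is a singularity, this produces an entire minimizer that is affine in a half-plane, where $z$ takes its largest value. An identity valid for Lipschitz solutions shows that such a map is affine everywhere.

For the second difficulty we show that the weight $|D\bu|^{-2}$ turns the inequality for $z$ into one whose constants do not depend on $h$. The resulting estimate allows us to pass from truncated functions $h$ to general ones.

Section \ref{Prelim} fixes notation. Section \ref{Subsolution} contains the inequalities for $z$, and Section \ref{Gradient} the gradient estimate. Sections \ref{Large} and \ref{Liouville} treat the case of truncated $h$. The proofs of Theorems \ref{Main} and \ref{Entire} are completed in Section \ref{Approximation}.

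\section{Preliminaries}\label{Prelim}
The integral of $\det D\bu$ depends only on the boundary values of $\bu \in W^{1,2}$. We may thus subtract from $h$ its tangent line at zero, and assume that $h(0) = h'(0) = 0$. Then $h \geq 0$ and $f(d) = \int_0^d t\,h''(t)\,dt \geq 0$. By convexity and \eqref{Doubling}, there is $s \in [1,3)$ such that
\begin{equation}\label{Growth}
f(d) \leq h(2d) \leq C(1 + |d| + h(d)), \qquad h(d) \leq C(1 + |d|^s).
\end{equation}

For a matrix $X$ we write $d = \det X$, and we call $p = h'(d)$ the pressure. The stress and the energy-momentum tensor are
\begin{equation}\label{Tensors}
\begin{split}
\sigma &= DF(X) = X + p \cof X, \\
T &= X^T\sigma - F I = \left(X^TX - \tfrac12|X|^2 I\right) + fI = zI - \cof(X^TX).
\end{split}
\end{equation}
We use the same letters for these quantities evaluated at $D\bu$. The outer and inner variation equations are
\begin{equation}\label{System}
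\dv \sigma = \bg, \qquad \dv T = D\bu^T \bg,
\end{equation}
with $\bg = \kappa(\bu - \bu_0)$. For smooth maps the first equation implies the second.

We say that $h$ is {\it truncated} if $h''$ has compact support. In this case $F$ has quadratic growth and $|\sigma| \leq C|X|$, so local minimizers satisfy both equations in the sense of distributions.

Averages are denoted by $\avg$, or by $(W)_B$ for the average of $W$ over $B$.

\section{A Scalar Subsolution}\label{Subsolution}
Let $\bu$ be a smooth solution of \eqref{System} with an arbitrary right side $\bg$. By \eqref{Tensors},
\begin{equation}\label{DefY}
Y := \dv \cof(D\bu^TD\bu) = \nabla z - D\bu^T\bg.
\end{equation}
The first inequality below is a form of the computation in \cite{BOP}.

\begin{lem}\label{Bochner}
If $|D\bu| \leq L$, then
\begin{equation}\label{Unweighted}
\dv Y \geq c|D^2\bu|^2 - C(|Y|^2 + |\bg|^2),
\end{equation}
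where $c, C > 0$ depend only on $L$ and $\max_{|d| \leq L^2} h''$. At any point where $D\bu \neq 0$, the weight $a := |D\bu|^{-2}$ satisfies
\begin{equation}\label{Weighted}
\dv(aY) \geq -a^2|Y|^2 - a|\bg|^2.
\end{equation}
\end{lem}

\begin{proof}
Direct differentiation gives
$$Y = (\bu_2 \cdot \bu_{12} - \bu_1 \cdot \bu_{22},\ \bu_1 \cdot \bu_{12} - \bu_2 \cdot \bu_{11}), \qquad \dv Y = 2(|\bu_{12}|^2 - \bu_{11} \cdot \bu_{22}).$$
Fix a point, and rotate the domain and target so that $D\bu = \operatorname{diag}(\lambda_1, \lambda_2)$ there. The $\lambda_i$ may have either sign. The second derivatives split into the triple
$$(\alpha, \beta, \gamma) = (u^1_{11},\, u^1_{22},\, u^2_{12})$$
and the triple obtained by exchanging the indices $1$ and $2$. We compute with the first, and write $\sum$ for the sum over both. We have
$$Y_1 = \lambda_2\gamma - \lambda_1\beta, \qquad \tfrac12\partial_1|D\bu|^2 = \lambda_1\alpha + \lambda_2\gamma, \qquad \dv Y = 2\sum(\gamma^2 - \alpha\beta).$$
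In particular,
\begin{equation}\label{Product}
\lambda_1\lambda_2\beta\gamma \geq -Y_1^2/4.
\end{equation}
With $H = h''(d) \geq 0$, the first component of the system reads
\begin{equation}\label{Component}
(1 + H\lambda_2^2)\alpha = g^1 - \beta - H\lambda_1\lambda_2\gamma.
\end{equation}
Hence
$$\gamma^2 - \alpha\beta = \gamma^2 + \frac{\beta^2 + H\lambda_1\lambda_2\beta\gamma - g^1\beta}{1 + H\lambda_2^2}.$$
Together with \eqref{Product}, and with \eqref{Component} to bound $\alpha$, this proves \eqref{Unweighted}.

For the second inequality we compute
\begin{align*}
\dv(aY) &= 2a^2\sum \left[(\lambda_1^2 + \lambda_2^2)(\gamma^2 - \alpha\beta) - (\lambda_1\alpha + \lambda_2\gamma)(\lambda_2\gamma - \lambda_1\beta)\right] \\
&= 2a^2\sum (\lambda_1\gamma - \lambda_2\alpha)(\lambda_1\gamma + \lambda_2\beta).
\end{align*}
Let $\theta = H\lambda_2^2/(1 + H\lambda_2^2) \in [0,1)$ and $G = \lambda_1\gamma + \lambda_2\beta$. By \eqref{Component},
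$$\lambda_1\gamma - \lambda_2\alpha = (1-\theta)(G - \lambda_2 g^1) + 2\theta\lambda_1\gamma.$$
The summand is therefore
$$(1-\theta)G(G - \lambda_2g^1) + 2\theta(\lambda_1^2\gamma^2 + \lambda_1\lambda_2\beta\gamma) \geq -\tfrac14(\lambda_2g^1)^2 - \tfrac12Y_1^2,$$
and \eqref{Weighted} follows.
\end{proof}

\begin{rem}\label{Subharmonic}
If $\bg = 0$ and $|D\bu| \leq L$, then \eqref{Unweighted} gives $\Delta e^{Nz} \geq c|D^2\bu|^2$ for $N$ large. Thus, if $z$ attains its supremum over a connected open set where $\bu$ is smooth, then $\bu$ is affine on that set.
\end{rem}

\section{Gradient Estimate}\label{Gradient}
We now bound $z$ in terms of its integral. The chain of points in the proof follows Domar \cite{Do}. Working on circles to limit the dependence on the ellipticity ratio is an idea used by Bella and Sch\"affner \cite{BS}.

\begin{prop}\label{Apriori}
Assume that $h$ is smooth and convex, with $0 \leq f(d) \leq C_1(1 + |d|^s)$ for some $s \in [1,3)$. Let $\bu \in C^\infty(B_1)$ solve \eqref{System}, with
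$$\int_{B_1} z\,dx + \|\bg\|_{L^4(B_1)} \leq \Lambda.$$
Then $z \leq C(\Lambda, C_1, s)$ in $B_{1/2}$.
\end{prop}

\begin{proof}
Constants depend on $\Lambda, C_1, s$, and $t$ denotes a large level. Since $z \leq C(1 + |D\bu|^{2s})$, we can choose $c_0 \in (0,1)$ so that $\mu = \mu(t) := c_0t^{1/s}$ satisfies
\begin{equation}\label{WeightBounds}
\frac{1}{4t} \leq a \leq \frac{1}{4\mu} \quad \text{ on } \{t < z \leq t + \mu\}.
\end{equation}
Let $A = A(t)$ be the measure of this set. Then $A \leq \Lambda/t$. The main claim is that if $B_{2r}(x_0) \Subset B_1$,
$$z \leq t + \mu \ \text{ in } B_{2r}(x_0), \qquad \text{and} \qquad z(x_0) \geq t + \mu/2,$$
then
\begin{equation}\label{Radius}
r^2 \leq C_2\,(t/\mu)^{1/2}A.
\end{equation}

{\bf Energy inequality.} Let $w = (z-k)_+$ with $k \geq t$, and let $\eta$ be a Lipschitz function such that $w\eta$ vanishes on the boundary of a ball contained in $B_{2r}(x_0)$. We test \eqref{Weighted} with $w\eta^2$ in this ball. Since $aw \leq 1/4$,
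$$\int aY \cdot \nabla(w\eta^2) \leq \frac14\int_{\{w > 0\}} (a|Y|^2 + |\bg|^2)\eta^2.$$
By \eqref{DefY} we have $a|\nabla z - Y|^2 \leq |\bg|^2$, so
\begin{equation}\label{Caccioppoli}
\int a|\nabla w|^2\eta^2 \leq C\int aw^2|\nabla\eta|^2 + C\int_{\{w>0\}}|\bg|^2\eta^2.
\end{equation}

{\bf Approximate maximum principle.} Let $\rho \leq r$, and let $k_0$ be the larger of $t$ and $\max_{\partial B_\rho(x_0)} z$. Set $m(k) = |\{z > k\} \cap B_\rho(x_0)|$. For $k \geq k_0$ we can take $\eta = 1$ in \eqref{Caccioppoli}, which gives $\int |\nabla w|^2 \leq Ct\,m(k)^{1/2}$. By the Sobolev inequality, for $k' > k$ we have
$$(k'-k)\,m(k') \leq C\,m(k)\,\|\nabla w\|_{L^2} \leq Ct^{1/2}m(k)^{5/4}.$$
Stampacchia's iteration yields
$$z(x_0) \leq k_0 + Ct^{1/2}A^{1/4} \leq k_0 + Ct^{1/4} \leq k_0 + \mu/4.$$
Hence $w := (z-t)_+$ is at least $\mu/4$ somewhere on each circle $\partial B_\rho(x_0)$.

{\bf Proof of the claim.} We may assume that $A < r^2/2$. Then for a set of $\rho \in (r/2,r)$ of measure at least $r/4$, the function $w$ also vanishes somewhere on $\partial B_\rho(x_0)$. It follows that $\int_{B_r(x_0)}|\nabla w| \geq \mu r/16$. Cauchy--Schwarz, \eqref{WeightBounds} and \eqref{Caccioppoli} with a standard cutoff give
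$$\mu^2r^2 \leq CtA\left(\mu Ar^{-2} + A^{1/2}\right).$$
If the first term dominates we get \eqref{Radius}. Otherwise $r^2 \leq Ct^{1/2}\mu^{-2}A \leq CA$, which is stronger.

{\bf Iteration.} Given $t_0$ large, define
$$\mu_j = \mu(t_j), \quad t_{j+1} = t_j + \mu_j/4, \quad A_j = A(t_j), \quad r_j^2 = 2C_2(t_j/\mu_j)^{1/2}A_j.$$
The intervals $(t_j, t_j + \mu_j]$ overlap at most four times, so $\sum t_jA_j \leq 4\Lambda$. Therefore
$$\Big(\sum r_j\Big)^2 \leq C\sum (t_j\mu_j)^{-1/2} \leq C\int_{t_0}^\infty t^{-\frac12 - \frac{3}{2s}}\,dt.$$
Since $s < 3$, we can fix $t_0$ so that $\sum r_j < 1/10$.

Assume that $z(x_0) \geq t_0 + \mu_0/2$ for some $x_0 \in B_{1/2}$. If $z(x_j) \geq t_j + \mu_j/2$, then $A_j > 0$ by continuity, and the claim gives a point $x_{j+1} \in B_{2r_j}(x_j)$ with
$$z(x_{j+1}) > t_j + \mu_j \geq t_{j+1} + \mu_{j+1}/2.$$
These points stay in $B_{3/4}$ and $z(x_j) \to \infty$, which is impossible.
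\end{proof}

\section{Large Gradients}\label{Large}
In this section and the next, $h$ is truncated and constants may depend on $h$. Our goal here is the following result, which does not use minimality.

\begin{prop}\label{Lipschitz}
Assume that $h$ is truncated, and that $\bu \in W^{1,2}_{loc}$ solves both equations in \eqref{System} with $\bg \in L^q_{loc}$ for all $q < \infty$. Then $\bu$ is locally Lipschitz.
\end{prop}

Lipschitz bounds have been obtained before from convexity at infinity \cite{CE} and from the Hopf differential \cite{IKO}. Our integrand is not convex at infinity, but the Hopf differential makes up for this.

\subsection{A two-point inequality}
Adding a linear function to $h$ changes neither $f$ nor \eqref{System}. In this section we use this freedom to assume that, for some $P \geq 0$ and $D > 0$,
$$h'(d) = \pm P \quad \text{ for } \pm d \geq D.$$
Note that $f$ is bounded. We identify a matrix $X$ with the pair $(\xi,\zeta) \in \mathbb{C}^2$ such that $Xw = \xi w + \zeta\bar w$, and we let $\Phi = \xi\bar\zeta$. Then
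$$|X|^2 = 2(|\xi|^2 + |\zeta|^2), \qquad d = |\xi|^2 - |\zeta|^2, \qquad \cof X = (\xi, -\zeta),$$
and $T - fI$ is the symmetric matrix of the quadratic form $2\operatorname{Re}(\Phi w^2)$. We can write
\begin{equation}\label{Splitting}
\sigma = (1+P)X + e, \qquad e = \big((p-P)\xi,\ -(p+P)\zeta\big).
\end{equation}
If $p \neq P$ then $|\xi| \leq |\zeta| + \sqrt D$, so $|\xi| \leq C(1+|\Phi|)^{1/2}$. The same holds for $\zeta$ if $p \neq -P$. In particular,
\begin{equation}\label{ErrorBound}
|e| \leq C(1 + |\Phi|)^{1/2}.
\end{equation}
Given two matrices $X, X'$, we use $\delta$ for the difference of any quantity between them, and we set
$$Q = |\delta X|^2 + |\delta T|^2 + |\delta p|^2.$$

\begin{lem}\label{TwoPoint}
For all $X, X'$ we have
\begin{equation}\label{Upper}
|\delta\sigma| \leq C(1 + |\Phi| + |\Phi'|)^{1/2}\,Q^{1/2}.
\end{equation}
Moreover, there exist $\epsilon, c, R > 0$ such that
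\begin{equation}\label{Lower}
\delta\sigma : \delta X - \epsilon\det\delta T \geq cQ \quad \text{ if } \max\{|X|, |X'|\} \geq R.
\end{equation}
\end{lem}

\begin{proof}
The difference $\delta[(p-P)\xi]$ vanishes unless one of the pressures, say $p'$, differs from $P$. In that case it equals $\xi'\delta p + (p-P)\delta\xi$, and $|\xi'| \leq C(1+|\Phi'|)^{1/2}$. The second component of $e$ is similar. This proves \eqref{Upper}.

For \eqref{Lower} we start from the identities
$$\delta\sigma : \delta X = |\delta X|^2 + \delta p\,\delta d + (p+p')\det\delta X, \qquad \det\delta T = |\delta f|^2 - 4|\delta\Phi|^2.$$
Assume that $p + p' > 0$. Then $d, d' \geq -D$, so $|\zeta| \leq |\xi| + \sqrt D$ and $|\zeta'| \leq |\xi'| + \sqrt D$. In particular, $|\xi| + |\xi'| \geq R/4$ for $R$ large. Since
$$\delta\Phi = \xi\,\overline{\delta\zeta} + \overline{\zeta'}\,\delta\xi = \xi'\,\overline{\delta\zeta} + \bar\zeta\,\delta\xi,$$
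we have
$$(|\xi| + |\xi'|)|\delta\zeta| \leq (|\zeta| + |\zeta'|)|\delta\xi| + 2|\delta\Phi|.$$
Thus $|\delta\zeta| - |\delta\xi| \leq CR^{-1}(|\delta\xi| + |\delta\Phi|)$. Since $\det\delta X = |\delta\xi|^2 - |\delta\zeta|^2$, we conclude that
$$(p+p')\det\delta X \geq -CR^{-1}(|\delta X|^2 + |\delta\Phi|^2).$$
If $p + p' < 0$, the same inequality follows by exchanging $\xi$ and $\zeta$. Finally, $|\delta f| \leq D|\delta p|$ and $|\delta p|^2 \leq C\,\delta p\,\delta d$. We obtain \eqref{Lower} by taking first $\epsilon$ small and then $R$ large.
\end{proof}

\subsection{Large averages persist}
Let $\bu$ be as in Proposition \ref{Lipschitz}. The second equation in \eqref{System} expresses $\bar\partial\Phi$ in terms of $\partial f$ and $D\bu^T\bg$. Since $f$ is bounded and $D\bu^T\bg \in L^q_{loc}$ for $q < 2$, we get $\Phi \in L^q_{loc}$ for all $q < \infty$. By \eqref{Splitting},
\begin{equation}\label{Poisson}
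(1+P)\Delta\bu = \bg - \dv e,
\end{equation}
so \eqref{ErrorBound} gives $D\bu \in L^q_{loc}$ for all $q < \infty$. Returning to the equation for $\Phi$, we find that $\Phi \in BMO_{loc}$.

Using Newtonian potentials, we can locally find $S = (S_1,S_2) \in W^{1,4}$ such that $\hat\sigma := \sigma - S_1$ and $\hat T := T - S_2$ are divergence-free. We write $\hat T = \cof D\Theta$.

The next lemma will be used twice. In it, $W$ denotes either $\Phi$ or $D\bu$.

\begin{lem}\label{Persistence}
Assume that in $B_1$ we have
\begin{gather*}
\|W\|_{BMO} + \|S\|_{W^{1,4}} \leq C_*, \qquad \Lambda \leq |(W)_{B_1}| \leq \Lambda + C_*, \\
\|D\bu - (D\bu)_{B_1}\|_{L^4} \leq C_*\sqrt\Lambda.
\end{gather*}
If $W = D\bu$, assume in addition that $|\Phi| \leq C_*$. If $\Lambda$ is large depending on $C_*$ and $h$, then $|W| \leq 2\Lambda$ almost everywhere in $B_{1/4}$.
\end{lem}

\begin{proof}
Constants are independent of $\Lambda$. Let $m_j(x)$ be the average of $W$ over $B_{2^{-j}}(x)$, and let $j_0 = \lceil\Lambda^{3/4}\rceil$. The $BMO$ bound gives
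$$|m_{j_0} - (W)_{B_1}| \leq Cj_0 \leq \Lambda/8 \quad \text{ in } B_{1/2}.$$
For $\gamma \in (0,1)$ of order $\Lambda^{-1/2}$, fixed below, define radii by $\rho_{j_0} = 1/2$ and $\rho_{j+1} = \rho_j - 8 \cdot 2^{-j\gamma/4}$. Since $j_0\gamma \geq c\Lambda^{1/4}$, they are all larger than $1/4$. We claim that, for $j \geq j_0$, if
\begin{equation}\label{Induction}
\Lambda/2 \leq |m_j| \leq 2\Lambda \quad \text{ in } B_{\rho_j},
\end{equation}
then
\begin{equation}\label{Increment}
|m_{j+1} - m_j| \leq C\Lambda\,2^{-j\gamma/8} \quad \text{ in } B_{\rho_{j+1}}.
\end{equation}
The right sides of \eqref{Increment} sum to less than $1$ over $j \geq j_0$. Hence \eqref{Induction} holds for all $j \geq j_0$ by induction, and the lemma follows.

To prove the claim, let $\ell = 2^{-j}$. We now take $\delta$ and $Q$ between the points $x+y$ and $x$, and we average over $|y| \leq 2\ell$. Set
$$q(x) = \ell^{-2}\avg_y Q.$$
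If $|D\bu(x)| \geq R$, then \eqref{Lower} holds for all $y$. If $|D\bu(x)| < R$, then \eqref{Lower} holds up to a bounded additive error, since it can fail only when both matrices are bounded. But in this case $W(x)$ is bounded, so for $x \in B_{\rho_j}$ we have
$$\ell^2q(x) \geq c|W(x) - m_j(x)|^2 \geq c\Lambda^2,$$
and the error can be absorbed. Thus, almost everywhere in $B_{\rho_j}$,
\begin{equation}\label{Pointwise}
c\,q \leq \ell^{-2}\avg_y\left[\delta\hat\sigma : D\delta\bu - \epsilon\det\delta\hat T + C|\delta S|^2\right].
\end{equation}

Fix $x_0 \in B_{\rho_{j+1}}$, let $r_0 = \ell^{\gamma/4}$, and let $\ell \leq r \leq r_0$. Let $\eta$ be a standard cutoff for $B_r(x_0)$ in $B_{2r}(x_0)$. We multiply \eqref{Pointwise} by $\eta^2$ and integrate by parts, using $\dv\hat\sigma = 0$ and $\det\delta\hat T = \det D\delta\Theta$. The terms in $S$ are controlled by $\int_{B_{4r}(x_0)}|DS|^2 \leq Cr$. For any constant vectors $b_y, b_y'$ we obtain
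\begin{equation}\label{Integrated}
\int\eta^2q \leq \frac{C}{\ell^2}\avg_y\int\eta|\nabla\eta|\left(|\delta\hat\sigma||\delta\bu - b_y| + |\delta\hat T||\delta\Theta - b_y'|\right) + Cr.
\end{equation}
Let $I(r) = \int_{B_r(x_0)}q$. We use \eqref{Integrated} in two ways.

First, take $r = r_0$, $b_y = (D\bu)_{B_1}y$ and $b_y' = 0$. By \eqref{Upper} and Young's inequality,
\begin{equation}\label{Top}
\begin{split}
I(r_0) &\leq Cr_0^{-2}\left(1 + \|1+|\Phi|\|_{L^2}\|D\bu - (D\bu)_{B_1}\|_{L^4}^2 + \|\hat T\|_{L^2}^2\right) \\
&\leq C\Lambda^2r_0^{-2},
\end{split}
\end{equation}
where the norms are taken on $B_1$.

Second, take $b_y$ and $b_y'$ to be the averages of $\delta\bu$ and $\delta\Theta$ over the annulus $B_{2r}(x_0) \setminus B_r(x_0)$. We have
$$\big\|(1+|\Phi|)^{1/2}\big\|_{L^4(B_{4r}(x_0))} \leq C\sqrt{\Lambda r}.$$
When $W = \Phi$ this follows from \eqref{Induction} and the $BMO$ bound, by covering with balls of radius $\ell$. When $W = D\bu$ it is immediate. We apply H\"older's inequality with exponents $2, 4, 4$ to the first product in \eqref{Integrated}, and Cauchy--Schwarz to the second. The Sobolev--Poincar\'e inequality on the annulus then gives
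$$I(r) \leq C_3\sqrt\Lambda\,\big(I(2r) - I(r) + r\big).$$

We now fill the hole, as in \cite{W}. Define $\gamma$ by $2^{-\gamma} = C_3\sqrt\Lambda/(1 + C_3\sqrt\Lambda)$, noting that $C_3$ does not depend on $\gamma$. Then $I(r) \leq 2^{-\gamma}I(2r) + r$. Iterating and using \eqref{Top}, we get
$$I(\ell) \leq C(\ell/r_0)^\gamma\Lambda^2r_0^{-2} \leq C\Lambda^2\ell^{\gamma/4}.$$
Since $|m_{j+1}(x_0) - m_j(x_0)|^2 \leq CI(\ell)$, this proves \eqref{Increment}.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{Lipschitz}}]
Fix $B_{2\rho_0} \Subset \Omega$ with $\rho_0 \leq 1$, and first take $W = \Phi$. Choose $\Lambda$ large, and in particular larger than the averages of $|W|$ over all balls $B_{\rho_0}(x)$ with $x \in B_{\rho_0}$. Let $x \in B_{\rho_0}$ be a Lebesgue point with $|W(x)| > \Lambda$, and let $\rho$ be the largest radius of the form $2^{-i}\rho_0$ such that $|(W)_{B_\rho(x)}| \geq \Lambda$.

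By the $BMO$ bound this average is at most $\Lambda + C$, and $\avg_{B_r(x)}|\Phi|^2 \leq C\Lambda^2$ for $\rho \leq r \leq \rho_0$. Let $\psi(r)^4 = \avg_{B_r(x)}|D\bu - (D\bu)_{B_r(x)}|^4$. Comparing $\bu$ with a harmonic map, and using \eqref{Poisson}, \eqref{ErrorBound} and the Calder\'on--Zygmund estimate, we get
$$\psi(\theta r) \leq C\theta\,\psi(r) + C(\theta)\sqrt\Lambda \quad \text{ for } \rho \leq r \leq \rho_0, \ \theta \in (0,1/2).$$
Hence $\psi(\rho) \leq C\sqrt\Lambda$. Lemma \ref{Persistence} thus applies to $\rho^{-1}\bu(x + \rho\,\cdot)$, after subtracting a constant from $S$, with $C_*$ independent of $x$ and $\Lambda$. We conclude that $|W(x)| \leq 2\Lambda$. So $\Phi$ is locally bounded.

It follows that $e$ is locally bounded, and \eqref{Poisson} gives $D\bu \in BMO_{loc}$. Repeating the argument with $W = D\bu$ completes the proof.
\end{proof}

\section{Liouville Theorem}\label{Liouville}
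We return to the normalization $h(0) = h'(0) = 0$, with $h$ still truncated. Then $F$ is smooth, $0 \leq F \leq C(1+|X|^2)$, and $F - |X|^2/2$ is quasiconvex. We say that $\bu$ is an $N$-almost minimizer if
$$\int_{B_r}F(D\bu) \leq \int_{B_r}F(D\bv) + Nr\int_{B_r}(1 + |D\bu|^2 + |D\bv|^2)$$
for all balls $B_r$ in its domain and all $\bv \in \bu + W^{1,2}_0(B_r)$. Minimizers correspond to $N = 0$. Let
$$\Exc(x,r) = \avg_{B_r(x)}|D\bu - (D\bu)_{B_r(x)}|^2.$$
We use two standard facts.

{\bf Small excess} (\cite{AF2}, and \cite{DK} for almost minimizers). Given $L$, there exist $\epsilon_0, \alpha, C > 0$ with the following property. If $\bu$ is an $N$-almost minimizer with $|D\bu| \leq L$, $Nr \leq \epsilon_0$ and $\Exc(x,r) \leq \epsilon_0$, then
$$[D\bu]_{C^\alpha(B_{r/2}(x))} \leq Cr^{-\alpha}.$$
In particular, a Lipschitz minimizer is smooth on an open set of full measure, which we call its regular set.

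{\bf Compactness.} If $\bu_j$ are uniformly Lipschitz $N_j$-almost minimizers, $N_j \to 0$, and $\bu_j \to \bw$ locally uniformly, then $\bw$ is a minimizer and $D\bu_j \to D\bw$ in $L^2_{loc}$. Indeed, interpolating between $\bw$ and $\bu_j$ in a thin annulus around a ball $B$ gives
$$\limsup\int_BF(D\bu_j) \leq \int_BF(D\bv) \quad \text{ for all } \bv \in \bw + W^{1,2}_0(B).$$
Both terms in $F$ are lower semicontinuous along the sequence. Hence $\bw$ is a minimizer, and the choice $\bv = \bw$ shows that the Dirichlet energies converge.

The next lemma plays the role of the Hopf lemma. It requires no smoothness.

\begin{lem}\label{HalfPlane}
Let $\bw$ be a Lipschitz solution on $\R^2$ of both equations in \eqref{System}, with $\bg = 0$. If $D\bw$ is a constant $A$ in a half-plane and $z(D\bw) \leq z(A)$ almost everywhere, then $\bw$ is affine.
\end{lem}

\begin{proof}
We may assume that $\bw = Ax + \phi$ with $\phi = 0$ in $\{x_2 < 0\}$. By \eqref{Tensors},
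$$T(A) - T(D\bw) = M + \cof(A^TD\phi + D\phi^TA),$$
where
$$M := (z(A) - z(D\bw))I + \cof(D\phi^TD\phi).$$
For $\psi \in C^2_c(\R^2)$ the matrix $\cof D^2\psi$ is divergence-free, so the term linear in $D\phi$ integrates to zero against $D^2\psi$. Since $\dv T = 0$, we get
$$\int M : D^2\psi = 0.$$
The matrix $M$ is bounded, vanishes in $\{x_2 < 0\}$, and satisfies
$$M_{22} \geq |\phi_1|^2, \qquad |M_{12}| \leq C|\phi_1|, \qquad \text{where } \phi_1 = \partial_1\phi.$$
Take $\psi = \chi(x_1/L)^2(R - x_2)_+^3$ in $\{x_2 \geq 0\}$, where $\chi$ is a cutoff equal to $1$ near zero. Absorbing the mixed term by Young's inequality, we find
$$\int\chi(x_1/L)^2(R-x_2)_+|\phi_1|^2\,dx \leq \frac{C(R)}{L}.$$
Letting $L \to \infty$ for each $R$ shows that $\phi = \phi(x_2)$.

The first equation in \eqref{System} now says that $\sigma(A + \phi' \otimes e_2)e_2$ is constant. This is the gradient at $b = \phi'$ of the strictly convex function $b \mapsto F(A + b \otimes e_2)$. Hence $\phi' = 0$.
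\end{proof}

\begin{thm}\label{LiouvilleThm}
If $h$ is truncated, then every Lipschitz minimizer of $\int F(D\bv)$ on $\R^2$ is affine.
\end{thm}

\begin{proof}
Assume that $\bv$ is not affine. Let $z_*$ be the supremum of $z(D\bv)$ over the regular set, and choose regular points $x_j$ along which $z \to z_*$. There is a smallest $r_j > 0$ such that $\Exc(x_j,r_j) = \epsilon_0$. Otherwise, the small excess theorem on large balls would make $\bv$ affine.

A subsequence of $r_j^{-1}(\bv(x_j + r_jx) - \bv(x_j))$ converges in $W^{1,2}_{loc}$, and in $C^1$ near the origin, to a minimizer $\bw$. It has excess $\epsilon_0$ in $B_1$, so it is not affine. Moreover, $z(D\bw) \leq z_*$ almost everywhere, with equality at the regular point $0$. By Remark \ref{Subharmonic}, the gradient $D\bw$ is a constant $A$ on the component $O$ of the regular set that contains $0$, and $z(A) = z_*$.

Since $O \neq \R^2$, some disk in $O$ touches $\partial O$ at a point $x_*$. This point is not regular, so $\Exc(x_*,r) > \epsilon_0$ for all $r$. A blowup limit of $\bw$ at $x_*$ is therefore a Lipschitz minimizer that is not affine. But its gradient is $A$ in a half-plane, and it satisfies $z \leq z(A)$. This contradicts Lemma \ref{HalfPlane}.
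\end{proof}

\begin{prop}\label{Truncated}
Theorem \ref{Main} holds when $h$ is truncated.
\end{prop}

\begin{proof}
By Proposition \ref{Lipschitz}, the minimizer $\bu$ is locally Lipschitz. By the Poincar\'e inequality it is locally an $N$-almost minimizer of $\int F(D\bu)$ for some $N$. Every blowup limit of $\bu$ is a Lipschitz minimizer on $\R^2$, hence affine by Theorem \ref{LiouvilleThm}. Since blowups converge strongly, the excess tends to zero at every point. Thus $\bu \in C^{1,\alpha}_{loc}$, and smoothness follows from the Schauder estimates for Legendre--Hadamard systems.
\end{proof}

\section{Removing the Truncation}\label{Approximation}
We approximate $h$ from below. Let $\chi$ be a smooth even function, non-increasing on $[0,\infty)$, that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Define truncated functions $h_k$ by
$$h_k''(d) = \chi(d/k)h''(d), \qquad h_k(0) = h_k'(0) = 0.$$
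They increase to $h$, and agree with $h$ on $[-k,k]$. We use the subscript $k$ for the associated quantities. If $d'$ is the point of $[-k,k]$ closest to $d$, then $f_k(d) \leq f(2d')$ and $h(d') \leq h_k(d)$. Hence \eqref{Growth} gives, uniformly in $k$,
\begin{equation}\label{Uniform}
0 \leq f_k(d) \leq C(1 + |d| + h_k(d)) \leq C'(1 + |d|^s).
\end{equation}

\begin{proof}[{\bf Proof of Theorem \ref{Main}}]
After translating and rescaling we may assume that $B_1 \Subset \Omega$. It suffices to prove that $\bu$ is smooth in $B_{1/4}$. Choose smooth maps $\bw_k \to \bu$ in $L^4(B_1)$, and let $\bv_k$ minimize
$$E_k(\bv) + \frac12\int_{B_1}|\bv - \bw_k|^2\,dx$$
in $\bu + W^{1,2}_0(B_1)$. Minimizers exist because nonnegative quasiconvex integrals of quadratic growth are weakly lower semicontinuous in $W^{1,2}$ \cite{AF1}. Up to a constant, this functional has the form \eqref{Energy}. So the $\bv_k$ are smooth in $B_1$ by Proposition \ref{Truncated}.

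Comparison with $\bu$ shows that the minimum value is at most $E(\bu) + o(1)$. Let $\bv$ be a weak limit of a subsequence of $\bv_k$. Lower semicontinuity of each $E_l$ and monotone convergence in $l$ give
$$E(\bv) + \frac12\int_{B_1}|\bv - \bu|^2\,dx \leq E(\bu).$$
Since $\bu$ is a minimizer, $\bv = \bu$.

The maps $\bv_k$ solve \eqref{System} for $h_k$, with $\bg_k = \kappa(\bv_k - \bu_0) + \bv_k - \bw_k$ bounded in $L^4(B_1)$. By \eqref{Uniform}, the functions $z_k(D\bv_k)$ are bounded in $L^1(B_1)$. Proposition \ref{Apriori} therefore gives $|D\bv_k| \leq L$ in $B_{1/2}$, with $L$ independent of $k$. In particular, for $k$ large the $\bv_k$ solve \eqref{System} in $B_{1/2}$ for $h$ itself.

We test \eqref{Unweighted} with $e^{Nz}\eta^2$, where $\eta$ is a cutoff and $N$ is large, and use \eqref{DefY}. This bounds $\bv_k$ in $W^{2,2}(B_{1/3})$ uniformly. Hence $\bu \in W^{2,2} \cap W^{1,\infty}(B_{1/3})$, and
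$$D^2F(D\bu)\,D^2\bu = \kappa(\bu - \bu_0) \quad \text{ almost everywhere.}$$

The rest is a standard perturbation argument. Fix $x \in B_{1/4}$ and let $\psi(r) = \|D^2\bu\|_{L^{4/3}(B_r(x))}$. We freeze the coefficients at $(D\bu)_{B_r(x)}$, which gives a constant coefficient Legendre--Hadamard system. By the H\"older and Sobolev--Poincar\'e inequalities, the error has $L^{4/3}$ norm at most $C\psi(r)\|D^2\bu\|_{L^2(B_r(x))}$. The Calder\'on--Zygmund estimate then gives
$$\psi(\theta r) \leq C\left(\theta^{3/2} + \|D^2\bu\|_{L^2(B_r(x))}\right)\psi(r) + Cr^{3/2}, \qquad \theta \in (0,1/2).$$
The $L^2$ norm tends to zero with $r$, uniformly in $x$. Hence $\psi(r) \leq Cr$, and $D\bu \in C^{1/2}$ by Morrey's lemma. The Schauder estimates complete the proof.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{Entire}}]
The map $\bu$ is smooth by Theorem \ref{Main}. By \eqref{Growth}, the averages of $z$ over $B_R$ are bounded along a sequence $R \to \infty$. Proposition \ref{Apriori}, applied to $R^{-1}\bu(Rx)$, shows that $D\bu$ is bounded on $\R^2$. By Remark \ref{Subharmonic}, the function $e^{Nz}$ is a bounded subharmonic function on the plane. It is thus constant, and $D^2\bu = 0$.
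\end{proof}

\end{document}
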